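\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fN}{\mathfrak N}
\newcommand{\nr}{\mathrm n}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\Snew}{\cF_{2k}(N)}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]

\begin{document}
\title[Beyond the stable range]{Beyond the stable range:\\ Gross points, short vectors, and non-vanishing mod $p$}
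\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper is about the number of newforms of large prime level whose central $L$-value is non-zero modulo a given prime $p$. We start with the formula that gives the question its meaning.

Let $K$ be an imaginary quadratic field with discriminant $-D$, character $\chi_{-D}$ and class number $h$, and put $u=|\cO_K^\times|/2$. For a character $\Psi$ of $\Pic(\cO_K)$, let $r_\Psi(n)$ be the sum of $\Psi$ over the integral ideals of norm $n$. The trivial character is written $1_K$. Let $N\geq5$ be a prime inert in $K$, and let $\Snew$ be the set of normalized newforms of weight $2k\geq 2$ on $\Gamma_0(N)$. For $f\in\Snew$ put
$$
L(s,f,\Psi)=\sum_{(n,N)=1}\frac{\chi_{-D}(n)}{n^{2s-2k+1}}\ \sum_{n\geq1}\frac{a_n(f)r_\Psi(n)}{n^s},
\qquad \langle f,f\rangle=\int_{Y_0(N)}|f|^2y^{2k-2}dxdy .
$$
The form $f$ corresponds to a form $\phi_f$ on the definite quaternion algebra of discriminant $N$. Let $\eta_f$ be the square of its norm, and let $P_f(\Psi)$ be its sum against $\Psi$ over the Gross points of discriminant $-D$. These are defined in section 2.1. Then
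\begin{equation}\label{gross}
\Lalg(k,f,\Psi):=\frac{2\,(2k-1)!\,u^2D^{k-1/2}}{(4\pi)^{2k}}\,\frac{L(k,f,\Psi)}{\langle f,f\rangle}
=\frac{P_f(\Psi)P_f(\overline\Psi)}{\eta_f}.
\end{equation}
This formula is due to Gross \cite{Gross} and Hatcher \cite{Hatcher}; see \cite[Theorems 1.2 and 1.8]{CST} for general $D$.

Fix a prime $p>2k+1$ different from $N$, and a place $\cP$ of $\overline\Q\subset\C$ above $p$, with valuation $v$. We scale $\phi_f$ to be integral at $\cP$ and non-zero modulo $\cP$. Then $\eta_f$ is the quaternionic congruence number of $f$. For an algebraic number $x$ we write $x\not\equiv0\pmod{\cP}$ when $v(x)\leq0$, that is, when the numerator of $x$ is prime to $\cP$.

Michel and Ramakrishnan \cite{MR} computed the average of $a_n(f)\Lalg(k,f,\Psi)$ over $f$ exactly. They found that it takes a very simple form in the \emph{stable range} $nD<N$. They deduced that, if $p\nmid h$ and $N$ is large, the algebraic part of $L(k,f,\Psi)$ is non-zero modulo $\cP$ for at least one $f$. (Their algebraic part differs from \eqref{gross} by a unit when $p\nmid D$.) File, Martin and Pitale \cite{FMP} extended this to Hilbert modular forms, again producing one form.

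The set $\Snew$ has about $(2k-1)N/12$ elements, and one expects non-vanishing for a positive proportion of them. The analytic methods that give such proportions over $\C$ rest on positivity and have no known analogue modulo $p$. Unless large Galois orbits are available, as in \cite{Vatsal}, the classical lower bounds modulo $p$ are about the square root of the size of the family. This is so for class numbers \cite{KO}, for quadratic twists \cite{OS} and for Dirichlet $L$-values \cite{BS}. We shall pass the square root in the level aspect, in every weight.

\subsection{Non-vanishing for a fixed character}
Put
$$
\cN(K,\Psi)=\Bigl\{f\in\Snew:\ \frac{\Lalg(k,f,\Psi)}{\eta_f}\not\equiv0\pmod{\cP}\Bigr\}.
$$
Division by the congruence number also occurs in Theorem 6 of \cite{MR}. It has no effect when $\eta_f$ is a unit, and otherwise it weakens the condition.

\begin{Theorem}\label{T1}
For every $\eps>0$ there is an $N_0(\eps)$ with the following property. Let $N\geq N_0(\eps)$ be a prime inert in $K$, and suppose that $D\leq N^{1/2-\eps}$. Then for every character $\Psi$ of $\Pic(\cO_K)$,
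$$
|\cN(K,\Psi)|\ \geq\ (N/D^2)^{2/3}\,N^{-\eps}.
$$
\end{Theorem}

The constant $N_0(\eps)$ does not depend on $k$, $p$, $K$ or $\Psi$, and $p$ may divide the class number. The stable range alone gives the exponent $1/2$. We record that bound too, because it needs no division by $\eta_f$.

\begin{Theorem}\label{T2}
Suppose that $p\nmid hD$. Let $r$ be the number of primes $q<\sqrt{N/D}$ with $q\not\equiv0,\pm1\pmod p$. Then $\Lalg(k,f,\Psi)\not\equiv0\pmod\cP$ for at least $r-1$ forms $f\in\Snew$.
\end{Theorem}

\subsection{Non-vanishing when the field varies}
We have $L(s,f,1_K)=L(s,f)L(s,f\otimes\chi_{-D})$. If the object of interest is the factor $L(k,f)$, then $K$ is auxiliary and may depend on $f$. This freedom raises the exponent.

\begin{Theorem}\label{T3}
For every $\eps>0$ there is an $N_1(\eps)$, independent of $k$ and $p$, such that for all primes $N\geq N_1(\eps)$,
$$
\Bigl|\,\bigcup_K\cN(K,1_K)\Bigr|\ \geq\ N^{4/5-\eps}.
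$$
Here $K$ runs over the imaginary quadratic fields with $D\leq N^{4/5}$ in which $N$ is inert.
\end{Theorem}

\subsection{Application to units and to theta series}
Call $f$ \emph{isolated} if its eigenvalues $a_n(f)$, $N\nmid n$, are not congruent modulo $\cP$ to those of another newform in $\Snew$, nor, when $k=1$, to those of the Eisenstein series.

\begin{Corollary}\label{C1}
If $f\in\cN(K,\Psi)$ is isolated, then $\eta_f$, $P_f(\Psi)$ and $\Lalg(k,f,\Psi)$ are units at $\cP$. Hence, in the setting of Theorem \ref{T1}, at least $(N/D^2)^{2/3}N^{-\eps}$ newforms either have a unit central value $\Lalg(k,f,\Psi)$ or are congruent to another eigenform. Theorem \ref{T3} has the corresponding consequence.
\end{Corollary}

\begin{Corollary}\label{C2}
For primes $N\geq N_1(\eps)$, the weight $3/2$ theta series of the Gross lattices of level $4N$ span a space of dimension at least $N^{4/5-\eps}$ modulo every odd prime.
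\end{Corollary}

These results fall short of what is expected in two ways. We do not reach a positive proportion. We also have no bound for the number of forms that are not isolated, so the second alternative in Corollary \ref{C1} is not excluded. Like the theorems of \cite{MR}, ours are unconditional statements about numerators.

\subsection{The method, and earlier work}
We pair the Gross points with an arbitrary ideal class, instead of with themselves. This gives one exact average formula for each ideal class, and these formulae are the rows of a matrix. The rank of the matrix modulo $\cP$ is, up to one, a lower bound for the number of forms we want. We then find a large triangular submatrix, using ideal classes whose lattices have one unusually short vector.

The passage from linear independence to non-vanishing is familiar for the winding element \cite{Merel,Parent,VdK,BM}. The longest range treated in those papers is about $\sqrt N$. Separating theta series by their first terms is an old device; see for example \cite{Kitaoka}. The minima of Gross lattices are studied in \cite{Kaneko,CG}, and the uniqueness statement in Lemma \ref{least} is in essence Kaneko's observation. The planes orthogonal to inseparable endomorphisms, which we use in section 5, appear in \cite{KS,Swanson}. Using the planes orthogonal to Frobenius, Kazalicki and Slijep\v cevi\'c \cite{KS} show that Gross vectors modulo $2$ span the functions on the $\F_N$-rational supersingular points. That space has dimension $N^{1/2+o(1)}$.

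\section{The weight $2$ case}

This section is an informal outline and is not used later. Take $k=1$ and $K=\Q(i)$, and let $E_0$ be the supersingular curve in characteristic $N$ with $j=1728$. Then $P_f(1_K)=\phi_f(E_0)$. For any supersingular curve $E$,
$$
\sum_f a_n(f)\,\frac{\phi_f(E_0)\,\phi_f(E)}{\eta_f}=\tfrac12\,\#\{\text{isogenies }E_0\to E\text{ of degree }n\},
$$
where the sum includes the Eisenstein series. The case $E=E_0$ is the formula of \cite{MR}.

The lattice $\mathrm{Hom}(E_0,E)$ has rank two over $\Z[i]$, and its two minima $m\leq m'$ satisfy $mm'\asymp N$. Sorting the curves $E$ by $m$ gives a triangular matrix of size about $\sqrt N$.

However, after a M\"obius inversion the shortest $\Z[i]$-line contributes to the single column $n=m$. If we delete the small columns, the row of $E$ begins at $m'$ instead. For a given $m$ there are about $m$ curves, and their second minima are spread over an interval of length about $m$ starting at $N/4m$. These intervals are disjoint for $m$ up to about $N^{1/3}$. So about $N^{2/3}$ rows begin in different columns.

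For Theorem \ref{T3} we use the ternary Gross lattice of $E$, with a dense plane in place of the short line. A plane contributes to many columns. We choose it to be anisotropic modulo $3$, so that it contributes to no column $\equiv3\pmod 9$.

\section{The main identity for all $k\geq1$}

\subsection{Preliminaries}
Standard facts about quaternion orders are taken from \cite{Voight}. Let $B$ be the quaternion algebra over $\Q$ ramified at $N$ and $\infty$, and let $B^0$ be its trace zero part. Write $\nr$ for the reduced norm of elements and ideals, and also for the norm on quadratic subfields and their ideals. Put $(x,y)=\frac12\tr(x\bar y)$.

Fix a maximal order $R$, with two-sided prime $\fN$ above $N$. The letters $I,J$ denote fractional right $R$-ideals. Let $R_J$ be the left order of $J$, and put $w_J=|R_J^\times|/2$. Every maximal order is of the form $R_J$. The \emph{Gross lattice} of $J$ is
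$$
S_J=\{x-\bar x:\ x\in R_J\}\simeq R_J/\Z .
$$
For the inner product $(\cdot,\cdot)$, the order $R_J$ has covolume $N/4$. The lattice $S_J$ is integral, with Gram determinant $4N^2$.

Let $\mathcal M$ be the space of functions $\phi(J,\nu)$ that are harmonic homogeneous polynomials of degree $k-1$ in $\nu\in B^0$ and satisfy $\phi(bJ,b\nu b^{-1})=\phi(J,\nu)$ for $b\in B^\times$. For $N\nmid n$ put
$$
T_n\phi(J,\nu)=\sum_{\substack{J'\subset J\\ \nr(J')=n\,\nr(J)}}\phi(J',n\nu),
\qquad
\langle\phi,\phi'\rangle=\sum_{[J]}\frac1{w_J}\int_{\nr(\nu)=1}\phi(J,\nu)\phi'(J,\nu)\,d\nu ,
$$
where $d\nu$ is the invariant probability measure on the sphere.

Let $\cF$ be $\Snew$, together with the Eisenstein series if $k=1$. By Eichler's theorem \cite{Eichler}, $\mathcal M$ has an orthogonal basis $(\phi_f)_{f\in\cF}$ with $T_n\phi_f=a_n(f)\phi_f$. We take $\phi_f$ with values in the totally real Hecke field of $f$. We scale it so that the least valuation of the numbers $\phi_f(J,\nu)$, $\nu\in S_J$, is zero, and we put $\eta_f=\langle\phi_f,\phi_f\rangle$.

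For each $K$ in which $N$ is inert, fix an embedding $K\subset B$ and an ideal $I$ whose left order $\cO=R_I$ contains $\cO_K$. Write $\cO_K=\Z[\tau]$ and $\omega=\tau-\bar\tau$, so that $\nr(\omega)=D$. Write $B=K\oplus jK$, with $jx=\bar xj$ for $x\in K$. The period in \eqref{gross} is
$$
P_f(\Psi)=\sum_{\fa\in\Pic(\cO_K)}\Psi(\fa)\,\phi_f(\fa I,\omega).
$$
It is integral at $\cP$.

The maximal orders containing $\cO_K$ are the $\fb\cO\fb^{-1}$, with $\fb$ an ideal of $K$. Hence $jI=\fb I\fN^e$ for some $\fb$ and some $e\in\{0,1\}$. By multiplicity one, $\phi_f(J\fN,\nu)=\pm\phi_f(J,\nu)$ with a sign depending only on $f$. Therefore
$$
\phi_f(\fa I,\omega)=\phi_f(j\fa I,-\omega)=\pm\phi_f(\bar\fa\fb I,\omega),
$$
and $P_f(\Psi)=\pm\Psi(\fb)P_f(\overline\Psi)$. By \eqref{gross}, for $f\in\Snew$,
\begin{equation}\label{crit}
f\in\cN(K,\Psi)\iff v\bigl(P_f(\Psi)/\eta_f\bigr)\leq0 .
\end{equation}

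\subsection{Lines and their degrees}
A \emph{$K$-line} is a subspace $\ell=xK$ of $B$, with $x\neq0$. Given $J$, put $\Lambda=JI^{-1}$. This is a right $\cO$-ideal with left order $R_J$, and every right $\cO$-ideal arises in this way. Write $\Lambda\cap\ell=x\fb_\ell$, where $\fb_\ell$ is a fractional ideal of $K$, and define
$$
m(\ell)=\frac{\nr(x)\,\nr(\fb_\ell)}{\nr(\Lambda)},\qquad \omega_\ell=m(\ell)\,x\omega x^{-1}.
$$
These two quantities and the class of $\fb_\ell$ do not depend on the choice of $x$. We call $m(\ell)$ the \emph{degree} of $\ell$ in $J$, or in $\Lambda$.

\begin{Lemma}\label{lines}
The degree of a line is a positive integer. If $N\nmid m$, then $\ell\mapsto\pm\omega_\ell$ is a bijection from the $K$-lines of degree $m$ in $J$ to the pairs $\pm\nu$ of primitive vectors of $S_J$ of norm $Dm^2$.
\end{Lemma}

\begin{proof}
Let $r$ be a prime. Write $\Lambda_r=g\cO_r$ and $(\Lambda\cap\ell)_r=gy\,\cO_{K,r}$, with $y\in\cO_r$. Then $m(\ell)$ is a unit times $\nr(y)$, which proves the first assertion. The sublattice $y\cO_{K,r}$ is saturated in $\cO_r$, so $y$ and $y\tau$ are linearly independent modulo $r$.

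Suppose that $r\neq N$, so that $\cO_r\simeq M_2(\Z_r)$. Up to a unit, $g^{-1}\omega_\ell g$ equals $z-\bar z$, where $z=y\tau\bar y$. Thus $\omega_\ell\in S_{J,r}$, and it is primitive if $z$ is not scalar modulo $r$. We check this modulo $r$.

If $y$ is invertible, then $z$ is a non-zero multiple of a conjugate of $\tau$, and $\tau$ is not scalar. If $y$ has rank one, then $z$ can be scalar only if it is zero. The image of $\bar y$ is $\ker y$, so $z=0$ would mean that $\tau$ preserves $\ker y$. Then $y\tau$ would be a multiple of $y$, which is false.

At $r=N$ the vector $x\omega x^{-1}$ has unit norm, so it is a primitive vector of $S_{J,N}$. Hence $\omega_\ell$ is primitive in $S_J$ whenever $N\nmid m(\ell)$.

Conversely, let $\nu\in S_J$ be primitive of norm $Dm^2$. By the Skolem--Noether theorem there is a unique line $xK$ with $x\omega x^{-1}=\nu/m$. The line belonging to $-\nu/m$ is $xjK$.

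For any line, the $N$-adic valuation of $m(\ell)$ is $0$ or $1$, because $y\notin N\cO_N$. It has the parity of the valuation of $\nr(x)/\nr(\Lambda)$, because $N$ is inert. Since $B$ is ramified at $N$, the valuation of $\nr(j)$ is odd. So exactly one of our two lines has degree prime to $N$. For that line $\omega_\ell=\pm(m(\ell)/m)\nu$ is primitive, and therefore $m(\ell)=m$.
\end{proof}

\subsection{The exact average formula}
Let $P_{k-1}$ be the Legendre polynomial of degree $k-1$. The reproducing kernel for harmonic polynomials of degree $k-1$ on $B^0$ is
$$
Z(\mu,\nu)=(2k-1)\bigl(\nr(\mu)\nr(\nu)\bigr)^{(k-1)/2}P_{k-1}\Bigl(\frac{(\mu,\nu)}{\sqrt{\nr(\mu)\nr(\nu)}}\Bigr).
$$
It is a polynomial in $(\mu,\nu)$ and $\nr(\mu)\nr(\nu)$ with coefficients in $\Z[1/2]$. Define algebraic integers $b_m(f,\Psi)$ by
$$
\sum_{n\geq1}\frac{a_n(f)}{n^s}=\sum_{n\geq1}\frac{n^{k-1}r_\Psi(n)}{n^s}\ \sum_{m\geq1}\frac{b_m(f,\Psi)}{m^s}.
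$$

\begin{Proposition}\label{exact}
For every $J$, every $\nu\in B^0$ and every $m$ prime to $N$,
\begin{equation}\label{main}
\sum_{f\in\cF}b_m(f,\Psi)\,\frac{P_f(\Psi)}{\eta_f}\,\phi_f(J,\nu)
=u\sum_{m(\ell)=m}\Psi(\fb_\ell)\,Z(\omega_\ell,\nu),
\end{equation}
where $\ell$ runs over the $K$-lines of degree $m$ in $J$.
\end{Proposition}

\begin{proof}
Fix an ideal $I'$ and $\mu\in B^0$. The right side of
\begin{equation}\label{kernel}
\sum_{f\in\cF}\frac{\phi_f(I',\mu)\,\phi_f(J,\nu)}{\eta_f}=\frac12\sum_{b\in B^\times,\ bI'=J}Z(b\mu b^{-1},\nu)
\end{equation}
is an element of $\mathcal M$ whose pairing with any $\phi$ is $\phi(I',\mu)$. So is the left side, and this proves \eqref{kernel}.

Apply $T_n$, take $(I',\mu)=(\fa I,\omega)$, and sum against $\Psi(\fa)$. The right side becomes
$$
\frac12\sum_{\fa}\Psi(\fa)\sum_b Z(n\,b\omega b^{-1},\nu),
$$
where $b\fa\subset\Lambda$ and $\nr(b)\nr(\fa)=n\,\nr(\Lambda)$. Sort the terms by the line $\ell=xK$ containing $b$, and write $b=x\beta$. The conditions say that $\fe=\beta\fa\fb_\ell^{-1}$ is integral and that $n=m(\ell)\nr(\fe)$. Each integral ideal $\fe$ comes from one class $\fa$ and $2u$ elements $\beta$, and $\Psi(\fa)=\Psi(\fb_\ell)\Psi(\fe)$. Hence
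\begin{equation}\label{pre}
\sum_{f\in\cF}a_n(f)\frac{P_f(\Psi)}{\eta_f}\phi_f(J,\nu)
=u\sum_{dm=n}d^{k-1}r_\Psi(d)\sum_{m(\ell)=m}\Psi(\fb_\ell)Z(\omega_\ell,\nu).
\end{equation}
Dirichlet inversion gives \eqref{main}.
\end{proof}

\section{A criterion for non-vanishing mod $p$}

\begin{Lemma}\label{rank}
Let $A$ be an $r\times r$ matrix that is integral at $\cP$ and has unit determinant. Suppose that $A=\sum_fA_f$, where each $A_f$ has algebraic entries and rank at most one. Then at least $r$ of the $A_f$ have an entry of valuation $\leq0$.
\end{Lemma}

\begin{proof}
Let $A'$ be the sum of those $A_f$ that have such an entry. All entries of $A-A'$ have positive valuation. So $A'$ is integral and congruent to $A$, and therefore has rank $r$.
\end{proof}

\begin{Lemma}\label{zonal}
If $\mu\in S_J$ is primitive, there is a $\nu\in S_J$ such that $Z(\mu,\nu)$ is a unit at $p$.
\end{Lemma}

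\begin{proof}
As $p\nmid2N$, the ternary quadratic space $S_J/pS_J$ is non-degenerate, so it is spanned by its isotropic vectors. Choose $\nu$ with $p\mid\nr(\nu)$ and $p\nmid(\mu,\nu)$. Then
$$
Z(\mu,\nu)\equiv(2k-1)\,2^{1-k}\binom{2k-2}{k-1}(\mu,\nu)^{k-1}\pmod p,
$$
and this is non-zero because $p>2k+1$.
\end{proof}

\begin{Proposition}\label{tri}
For $1\leq i\leq r$, let $K_i$ be an imaginary quadratic field in which $N$ is inert, $\Psi_i$ a character of its class group, $m_i$ a positive integer prime to $N$, and $J_i$ an ideal. Suppose that
\begin{itemize}
\item[(a)] there is exactly one $K_i$-line of degree $m_i$ in $J_i$;
\item[(b)] for $i'<i$ there is no $K_{i'}$-line of degree $m_{i'}$ in $J_i$.
\end{itemize}
Then $\bigcup_i\cN(K_i,\Psi_i)$ has at least $r-1$ elements.
\end{Proposition}

\begin{proof}
Let $\ell_i$ be the line in (a). By Lemmas \ref{lines} and \ref{zonal} we can choose $\nu_i\in S_{J_i}$ such that $Z(\omega_{\ell_i},\nu_i)$ is a unit. Let $A_{ii'}$ be the right side of \eqref{main} for $(J_i,\nu_i)$ and $(K_{i'},\Psi_{i'},m_{i'})$. The matrix $A$ is integral and triangular. Its diagonal entries are units, since $u\leq3<p$.

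The left side of \eqref{main} writes $A$ as the sum over $f\in\cF$ of the matrices
$$
(A_f)_{ii'}=\phi_f(J_i,\nu_i)\cdot b_{m_{i'}}(f,\Psi_{i'})\frac{P_f(\Psi_{i'})}{\eta_f},
$$
each of rank at most one. If $A_f$ has an entry of valuation $\leq0$, then $v(P_f(\Psi_{i'})/\eta_f)\leq0$ for some $i'$. Now apply Lemma \ref{rank}, discard the Eisenstein series, and use \eqref{crit}.
\end{proof}

\section{Non-vanishing for a fixed character}

\subsection{Ideals with one short line}
We have $\cO\cap K=\cO_K$. The projection of $\cO$ to $jK$ is $j\fc$ for a fractional ideal $\fc$ of $K$. The lattices $\cO$, $\cO_K$ and $j\fc$ have covolumes $N/4$, $\sqrt D/2$ and $\nr(j)\nr(\fc)\sqrt D/2$. Hence
\begin{equation}\label{covol}
\nr(j)\,\nr(\fc)=N/D .
\end{equation}
Since $\fc$ is a projective $\cO_K$-module, there is a coset $\Omega$ of $\fc^{-1}$ in $K$ such that
$$
\cO=\cO_K\oplus(\lambda+j)\fc\qquad\text{for all }\lambda\in\Omega .
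$$
For $\mu\in K$ put
$$
Q(\mu)=\nr(\fc)\nr(\mu),\qquad F(\mu)=Q(\mu)+N/D .
$$
On $\fc^{-1}$, $Q$ is an integral binary form of discriminant $-D$. For $\lambda\in\Omega$ the number $F(\lambda)$ is the degree of $(\lambda+j)K$ in $\cO$, so it is an integer. Thus $Q(\lambda+z)-Q(\lambda)-Q(z)\in\Z$ for all $z\in\fc^{-1}$, and this gives $D\Omega\subset\fc^{-1}$.

Let $q\nmid2DN$ be a prime. We may identify $\Omega/q\fc^{-1}$ with $\fc^{-1}/q\fc^{-1}\simeq\F_q^2$. The congruence $F(\lambda)\equiv0\pmod q$ then defines a smooth conic $C_q$ with $q-\chi_{-D}(q)$ points.

\begin{Lemma}\label{ideal}
Let $\lambda\in\Omega$ with $q\mid F(\lambda)$. Then $\Lambda=q\cO_K\oplus(\lambda+j)\fc$ is a right $\cO$-ideal of norm $q$. The degrees of the $K$-lines in $\Lambda$ are as follows:
\begin{itemize}
\item[(i)] the line $K$ has degree $q$;
\item[(ii)] for $\mu\in\lambda+q\fc^{-1}$, the line $(\mu+j)K$ has degree $F(\mu)/q$;
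\item[(iii)] every other line has degree at least $2N/(Dq)$.
\end{itemize}
\end{Lemma}

\begin{proof}
The lattice $\Lambda$ contains $q\cO$. Its image in $\cO/q\cO\simeq M_2(\F_q)$ is the plane $y\cO_K$, where $y=(\lambda+j)c$ and $c\in\fc$ generates $\fc$ at $q$. Since $q\mid F(\lambda)$, the matrix $y$ has rank one. So $yM_2(\F_q)$ is also a plane, and it equals $y\cO_K$. Hence $\Lambda$ is a right ideal of index $q^2$, that is, of norm $q$.

Part (i) follows from $\Lambda\cap K=q\cO_K$. Any other line is $(\mu+j)K$ for a unique $\mu\in K$. It meets $\Lambda$ in $(\mu+j)\fb$ with $\fb\subset\fc$, and $\fb=\fc$ exactly when $(\mu-\lambda)\fc\subset q\cO_K$. By \eqref{covol} its degree is $[\fc:\fb]F(\mu)/q$. As $F(\mu)\geq N/D$, this gives (ii) and (iii).
\end{proof}

\begin{Lemma}\label{voronoi}
For at least $q-7$ of the classes in $C_q$, the minimum of $Q$ on the class is attained at a single point $\lambda$. This point satisfies $Q(\lambda)\leq q^2D/3$.
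\end{Lemma}

\begin{proof}
Both vectors of a reduced basis of $\fc^{-1}$ have $Q\leq D/3$. So every class modulo $q\fc^{-1}$ contains a point with $Q\leq q^2D/3$.

If the minimum is attained twice, then a minimal point $\lambda$ lies on an edge of the Voronoi cell of $q\fc^{-1}$. This means that $Q(\lambda-qz)=Q(\lambda)$, where $z$ belongs to one of at most three pairs $\pm z$ of primitive vectors of $\fc^{-1}$. Then
$$
\nr(\fc)\,\tr(\lambda\bar z)=qQ(z)\equiv0\pmod q .
$$
Since $q\nmid D$, this congruence defines a line in $\F_q^2$, and a line meets $C_q$ in at most two points. So at most six classes are lost, out of at least $q-1$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Put $M=(N/D^2)^{1/3}$, so that $M\geq N^{2\eps/3}$. Let $q$ run over the primes in $(M/2,M]$ that do not divide $2DN$. For large $N$ there are $\gg M/\log N$ of them, because $D$ has $O_\eps(1)$ prime factors exceeding $M/2$.

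For each $\lambda$ given by Lemma \ref{voronoi}, the integer $m(q,\lambda)=F(\lambda)/q$ satisfies
\begin{equation}\label{window}
\frac N{Dq}\ \leq\ m(q,\lambda)\ \leq\ \frac N{Dq}+\frac{MD}3\ =\ \frac N{Dq}+\frac{N}{3DM^2}.
\end{equation}
In particular $M<m(q,\lambda)<2N/(Dq)<N$. Consider the ideal of Lemma \ref{ideal}. Among its lines of degree greater than $M$, exactly one has the least degree, and that degree is $m(q,\lambda)$.

We count the distinct values of $m(q,\lambda)$. For $q<q'\leq M$ we have $N/(Dq)-N/(Dq')\geq N/(DM^2)$. So the intervals \eqref{window} are disjoint, and the value $m=m(q,\lambda)$ determines $q$. The vector $D\lambda\in\fc^{-1}$ then satisfies
$$
Q(D\lambda)=D(Dqm-N).
$$
The right side is a positive integer less than $N^2$, so there are $O_\eps(N^{\eps/2})$ possibilities for $\lambda$. Hence $m(q,\lambda)$ takes $r$ distinct values, where
$$
r\gg_\eps M^2N^{-\eps/2}/\log N .
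$$

List these values as $m_1<\dots<m_r$. For each $i$ choose a pair $(q,\lambda)$ giving $m_i$, let $\Lambda_i$ be its ideal, and put $J_i=\Lambda_iI$. Proposition \ref{tri} applies with all $(K_i,\Psi_i)$ equal to $(K,\Psi)$. For large $N$ we obtain $|\cN(K,\Psi)|\geq r-1\geq M^2N^{-\eps}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{T2}}
Take $J=\fa I$, so that $\Lambda=\fa\cO$. The line $K$ has degree $1$, with $\fb_\ell=\fa$. The projection of $\Lambda$ to $jK$ is $j\bar\fa\fc$, so by \eqref{covol} every other line has degree at least $N/D$.

Put $\nu=\omega$ in \eqref{pre} and sum against $\overline\Psi(\fa)$. Write $L_f=P_f(\Psi)P_f(\overline\Psi)/\eta_f$ and $C=(2k-1)D^{k-1}uh$; the latter is a unit. We recover the stable formula of \cite{MR}:
$$
\sum_{f\in\cF}L_f\,a_n(f)=C\,n^{k-1}r_\Psi(n)\qquad(n<N/D).
$$
For a prime $q\neq N$ we have
$$
b_q(f,\Psi)=a_q(f)-q^{k-1}r_\Psi(q),\qquad a_q(f)^2=a_{q^2}(f)+q^{2k-1},
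$$
and $r_\Psi(q)^2=r_\Psi(q^2)+\chi_{-D}(q)$. So for primes $q,q'<\sqrt{N/D}$,
$$
\sum_{f\in\cF}L_f\,b_q(f,\Psi)\,b_{q'}(f,\Psi)=
\begin{cases}C\,q^{2k-2}\bigl(q-\chi_{-D}(q)\bigr)&\text{if }q=q',\\ 0&\text{otherwise.}\end{cases}
$$
Restrict to primes $\not\equiv0,\pm1\pmod p$, apply Lemma \ref{rank}, and discard the Eisenstein series. \hfill$\Box$

\section{Non-vanishing when the field varies}

Fix $0<\delta<1/10$. In this section $N$ is large in terms of $\delta$, and implied constants depend only on $\delta$. The letter $q$ denotes a prime with
$$
2N^{1/5}<q\leq4N^{1/5},\qquad q\equiv N\pmod 3 .
$$

\subsection{Slicing a Gross lattice}
The prime $N$ ramifies in $E=\Q(\sqrt{-Nq})$. So we may fix $\xi\in B^0$ with $\nr(\xi)=Nq$, and identify $E$ with $\Q(\xi)$. Suppose that $\xi\in R_J$, and put
$$
t(\nu)=(\xi,\nu)/N\quad(\nu\in S_J),\qquad \Gamma_J=S_J\cap\xi^\perp .
$$

We claim that $t(S_J)=\Z$. The two-sided prime of $R_J$ above $N$ is $\fN_J=\{x\in R_J:N\mid\nr(x)\}$, and $N^{-1}\fN_J$ is the dual of $R_J$ for the form $\tr(x\bar y)$. The element $\xi$ lies in $\fN_J$, and it is primitive there because $\nr(\xi)/N$ is squarefree. Since $t(x-\bar x)=\tr(\xi\bar x)/N$, the claim follows.

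Let $\nu^\perp=\nu-t(\nu)\xi/q$ be the projection of $\nu$ to $\xi^\perp$. Then
\begin{equation}\label{layers}
\nr(\nu)=t(\nu)^2\,\frac Nq+\nr(\nu^\perp).
\end{equation}
Consequently $\Gamma_J$ has Gram determinant $4N^2/(N/q)=4Nq$. After orienting the plane $\xi^\perp\subset B^0$, we regard $\Gamma_J$ as a proper class of forms $ax^2+2bxy+cy^2$ with $a,b,c\in\Z$ and $ac-b^2=4Nq$.

The number of such classes that represent $a$ primitively is at most
\begin{equation}\label{rho}
\rho(a)=\#\{b\bmod a:\ b^2\equiv-4Nq\!\!\pmod a\}\ \leq\ 8\,d(a).
\end{equation}
Here $d$ is the divisor function, and the inequality holds because $Nq$ is odd and squarefree. Call a class \emph{round} if its minimum is at least $N^{3/5-\delta}$.

\begin{Lemma}\label{many}
For each $q$, the number of round classes of the form $\Gamma_J$ is $\gg N^{3/5-\delta/2}$.
\end{Lemma}

\begin{proof}
Choose $J$ with $\cO_E\subset R_J$. For every ideal $\fe$ of $E$ we also have $\xi\in R_{\fe J}$. The plane $\xi^\perp$ is a one-dimensional left vector space over $E$, and $e\nu e^{-1}=e\bar e^{\,-1}\nu$ for $e\in E^\times$ and $\nu\in\xi^\perp$. Applying this with local generators of $\fe$, we find
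$$
\cO_E\,\Gamma_{\fe J}=\fe\,\bar\fe^{\,-1}\,\cO_E\,\Gamma_J .
$$

The proper isometries of $\xi^\perp$ are the multiplications by elements of $E$ of norm one. So the proper class of $\Gamma_{\fe J}$ determines the ideal class of $\fe\bar\fe^{-1}$, which is that of $\fe^2$. At most three primes ramify in $E$, so by genus theory we obtain at least $h_E/4$ classes. By Siegel's theorem, $h_E\gg N^{3/5-\delta/2}$.

By \eqref{rho}, only $O(N^{3/5-\delta}\log N)$ classes fail to be round.
\end{proof}

\begin{Lemma}\label{least}
Suppose that $\Gamma_J$ is round. Then $S_J$ represents an integer $\equiv3\pmod9$, and the least such integer $\Delta=\Delta(J)$ satisfies
\begin{equation}\label{window2}
0<\Delta-N/q\ll N^{3/5+\delta}.
\end{equation}
There are exactly two vectors $\pm\nu$ of norm $\Delta$ in $S_J$. They have $t(\nu)=\pm1$, and in particular they are primitive.
\end{Lemma}

\begin{proof}
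The determinant of $\Gamma_J$ is $\equiv1\pmod3$, so $\Gamma_J$ is anisotropic modulo $3$. A vector of $\Gamma_J$ with norm divisible by $3$ therefore has norm divisible by $9$. Thus no vector with $t=0$ has norm $\equiv3\pmod9$.

Take $\nu_0\in S_J$ with $t(\nu_0)=1$. Since $2\xi\in S_J$, we have $\nu_0^\perp\in\Gamma_J\otimes\Z_3$. This unimodular binary lattice represents every unit of $\Z_3$, and in particular $3-N/q$. By \eqref{layers}, there is a coset of $9\Gamma_J$ in $\nu_0+\Gamma_J$ on which the norm is $\equiv3\pmod9$.

As $\Gamma_J$ is round, the vectors of a reduced basis have norm $\ll Nq/N^{3/5-\delta}\ll N^{3/5+\delta}$. So this coset contains a vector with $\nr(\nu^\perp)\ll N^{3/5+\delta}$. Hence $\Delta$ exists and satisfies the upper bound in \eqref{window2}.

In particular $\Delta<4N/q$. By \eqref{layers} and the first paragraph, every vector of norm $\Delta$ has $t=\pm1$. This gives $\Delta\geq N/q$, and equality is impossible since $N/q$ is not an integer.

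Finally, suppose that $\nu'\neq\pm\nu$ both have norm $\Delta$. Then $\nu+\nu'$ and $\nu-\nu'$ are non-zero and orthogonal, so they anticommute. Their norms are at most $4\Delta<N$, so both have non-zero image in the field $R_J/\fN_J\simeq\F_{N^2}$. Non-zero elements of a field of odd characteristic cannot anticommute, and we have a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
For each $q$, and each class counted in Lemma \ref{many}, choose one ideal $J$ with $\Gamma_J$ in that class. By the prime number theorem modulo $3$, the number of pairs $(q,\Gamma_J)$ obtained is $\gg N^{4/5-\delta}$.

We bound the number of pairs that give the same value $\Delta=\Delta(J)$. By \eqref{window2},
$$
N^{4/5}/4<\Delta\leq N^{4/5}\qquad\text{and}\qquad 0<q-N/\Delta\ll N^\delta .
$$
So $\Delta$ leaves $O(N^\delta)$ choices for $q$.

Now fix $q$ as well. If $\nu\in S_J$ has norm $\Delta$ and $t(\nu)=1$, then $2q\nu^\perp=2q\nu-2\xi$ lies in $\Gamma_J$. Its norm is
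$$
n=4q(q\Delta-N).
$$
This positive integer depends only on $q$ and $\Delta$, and it is less than $N^2$. By \eqref{rho}, the number of classes representing it is at most $\sum_{e^2\mid n}\rho(n/e^2)\ll N^\delta$.

Therefore $\Delta(J)$ takes $r\gg N^{4/5-3\delta}$ distinct values $\Delta_1<\dots<\Delta_r$. Among our ideals choose $J_i$ with $\Delta(J_i)=\Delta_i$. By Lemma \ref{least},
\begin{equation}\label{stair}
\#\{\nu\in S_{J_i}:\nr(\nu)=\Delta_{i'}\}=
\begin{cases}2&\text{if }i'=i,\\0&\text{if }i'<i,\end{cases}
\end{equation}
and the two vectors in the first case are primitive.

If $\nu=x-\bar x$, then $-\nr(\nu)$ is the discriminant of $\Z[x]$. So $\Delta_i=D_im_i^2$, where $-D_i$ is the discriminant of a field $K_i$ that embeds in $B$. Since $D_im_i^2\leq N^{4/5}$, the prime $N$ divides neither $D_i$ nor $m_i$, and it is inert in $K_i$.

By \eqref{stair} and Lemma \ref{lines}, the data $(K_i,1_{K_i},m_i,J_i)$ satisfy the hypotheses of Proposition \ref{tri}. The theorem follows on taking $\delta<\eps/4$. \hfill$\Box$

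\section{Units and theta series}

\subsection{Proof of Corollary \ref{C1}}
Call $\phi\in\mathcal M$ integral if $\phi(J,\nu)$ is algebraic and integral at $\cP$ whenever $\nu\in S_J$. If $J'\subset J$ and $\nr(J')=n\,\nr(J)$, then $nJ\subset J'$, and so $nS_J\subset S_{J'}$. Thus $T_n$ preserves integrality.

Let $f$ be isolated. For each $g\neq f$ in $\cF$, choose $n_g$ prime to $N$ such that $a_{n_g}(f)-a_{n_g}(g)$ is a unit. For $\mu\in S_{I'}$ the right side of \eqref{kernel} is integral. Applying $\prod_{g\neq f}(T_{n_g}-a_{n_g}(g))$ to \eqref{kernel}, we find that
$$
\phi_f(I',\mu)\,\phi_f(J,\nu)/\eta_f
$$
is integral for all $\mu\in S_{I'}$ and $\nu\in S_J$. By the scaling of $\phi_f$, this gives $v(\eta_f)\leq0$.

If also $f\in\cN(K,\Psi)$, then \eqref{crit} gives $0\leq v(P_f(\Psi))\leq v(\eta_f)\leq0$. So $P_f(\Psi)$ and $\eta_f$ are units. By \eqref{gross}, so is $\Lalg(k,f,\Psi)$. \hfill$\Box$

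\subsection{Proof of Corollary \ref{C2}}
The numbers \eqref{stair} are Fourier coefficients of the theta series $\sum_{\nu\in S_{J_i}}e^{2\pi i\,\nr(\nu)z}$. They form a triangular matrix of determinant $2^r$. So these $r$ series are linearly independent modulo every odd prime. \hfill$\Box$

\end{document}
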